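\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ft}{\mathfrak{t}}
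\newcommand{\vir}{\mathrm{vir}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\RHom}{R\mathcal{H}om_\pi}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Degrees of secant varieties of surfaces and Seiberg--Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the secant $(k-1)$-planes of a sufficiently positively embedded
surface that meet a general linear space, for all $k$ up to the value at
which they fill the ambient space. The Segre numbers of Lehn's conjecture
give this count when the embedding is $(k-1)$-very ample. We determine the
correction in the remaining range. For surfaces with a holomorphic
$2$-form, the result is a closed formula in the Seiberg--Witten invariants.
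\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper computes the degrees of all secant varieties of a smooth
projective surface in a sufficiently positive embedding, each counted with
the number of secant planes through its general point
(Theorem~\ref{thm:main} and Proposition~\ref{prop:large}).

The main application is a closed formula for surfaces with $p_g>0$
(Theorem~\ref{thm:sw}). It gives in particular the number of minimal Waring
decompositions of a general point with respect to a K3 surface, an abelian
surface, or a minimal surface of general type with $p_g>0$
(Corollary~\ref{cor:explicit}). For $\PP^1\times\PP^1$, no restriction on
the bidegree is needed (Corollary~\ref{cor:quadric}).

To explain the problem, let $S\subset\PP^{N-1}$ be embedded by the complete
linear system of a line bundle $L$. The closure $\sigma_k$ of the union of
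the spans of $k$ points of $S$ has expected dimension $3k-1$. Its expected
degree is the Segre number
\[
s_k(L)=\int_{S^{[k]}}s_{2k}(L^{[k]})
\]
of the tautological bundle on the Hilbert scheme of points. Write $K=K_S$
and $\chi=\chi(\OO_S)$. Lehn \cite{Lehn} conjectured, and Voisin
\cite{Voisin} and Marian--Oprea--Pandharipande \cite{MOP1,MOP2} proved, that
for every surface and every line bundle
\begin{equation}\label{eq:lehn}
\mathsf S_L(z):=\sum_{k\ge0}s_k(L)z^k
=\frac{(1-w)^a(1-2w)^b}{(1-6w+6w^2)^{\chi(L)}},
\qquad z=\frac{w(1-w)(1-2w)^4}{(1-6w+6w^2)^3},
\end{equation}
where $a=K(L-2K)$ and $b=(L-K)^2+3\chi$.

The number $s_k(L)$ is enumerative if $L$ is $(k-1)$-very ample, that is,
if every subscheme of length $k$ imposes independent conditions on $|L|$.
This covers all $k\le N/3$ for a K3 surface whose Picard group is generated
by $L$ (see \cite{Voisin}), but it is usually a small part of the range.
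For $L=dA$ with $A$ ample, points on a fixed curve become dependent once $k$
exceeds a linear function of $d$, whereas $N/3$ is quadratic in $d$. Beyond
the linear range the Segre number can be far from the true count. A general
ternary quintic is a sum of seven fifth powers in exactly one way, while
$s_7(\OO_{\PP^2}(5))=-741$.

Apart from cases with determinantal equations, little seems to be known in
this range. Ciliberto--Russo \cite{CR} prove lower bounds and study the
surfaces attaining them. For the plane with $3k=N$, Ranestad--Schreyer
\cite[0.5]{RS} ask for the number of decompositions and treat degrees up to
eight, and Hauenstein--Oeding--Ottaviani--Sommese \cite{HOOS} compute the
next two cases numerically. We are not aware of an earlier formula, proved
or conjectured, for an arbitrary surface.

Our starting point is the method of Reider \cite{Reider} and
Beltrametti--Sommese \cite{BS}, which attaches an unstable rank two sheaf to
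a dependent subscheme. We treat all these sheaves at once by varying the
stability condition for pairs, as Thaddeus \cite{Th1,Th2} did for curves and
Mochizuki \cite{Mo} did for surfaces. The spaces of pairs that occur have
negative virtual dimension, so their usual virtual cycles vanish. The new
step is to give them a second virtual cycle, of dimension zero, which
measures the excess contribution to $s_k(L)$ and still obeys a wall-crossing
formula.

\subsection{Main definition and result}\label{sec:defs}

Let $S$ be a smooth connected complex projective surface and $L$ a line
bundle on $S$. Put $N=h^0(L)$, and fix $k\ge1$ with $3k\le N$. The space
$H^0(L)$ defines a linear system of sections of $\OO(1)$ on the
$(3k-1)$-dimensional variety $\PP(L^{[k]})$.

\begin{definition}
The \emph{secant number} $\nu_k(L)$ is the number of common zeros, outside
the base locus, of $3k-1$ general members of this linear system.
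\end{definition}

Suppose that $L$ is very ample. If $\dim\sigma_k=3k-1$, then $\nu_k(L)$ is
$\deg\sigma_k$ times the number of sets of $k$ points whose span contains a
given general point of $\sigma_k$. Otherwise $\nu_k(L)=0$. For $3k=N$, it is
the number of ways to write a general vector of $H^0(L)^\vee$ as an
unordered sum of $k$ vectors on the cone over $S$.

Put $M=L-K$ and fix an ample divisor $h$. For $\beta\in H^2(S,\ZZ)$, let
$\Hilb^\beta$ be the Hilbert scheme of effective divisors of class $\beta$,
with universal divisor $\cD$. Define
\[
n(\beta)=k-\beta(M-\beta),\qquad
\cB=\{\beta:\ \Hilb^\beta\neq\emptyset,\ \ 2\beta h<Mh,\ \ n(\beta)\ge0\}.
\]
The set $\cB$ is finite. We assume the following conditions:
\begin{enumerate}
\item $H^1(L)=H^2(L)=0$.
\item $Mh>0$ and $M^2>4k$.
\item $\dim\Hilb^\beta<\beta(L-2K-\beta)$ for every nonzero $\beta\in\cB$.
\end{enumerate}

By D\"urr--Kabanov--Okonek \cite{DKO}, the scheme $\Hilb^\beta$ has a
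perfect obstruction theory with virtual tangent complex
$R\pi_*\OO_\cD(\cD)$, of rank $\beta(\beta-K)/2$. On
$\Hilb^\beta\times S^{[n_1]}\times S^{[n_2]}\times S$, let $\cI_1,\cI_2$ be
the universal ideal sheaves and set
\[
\cE_1=\cI_1(\cD),\qquad \cE_2=\cI_2(M-\cD).
\]
For a $K$-theory class $V$, put $\bar c(V)=(-1)^{\rk V}c(V^\vee)$, where $c$
is the total Chern class. We define
\begin{equation}\label{eq:W}
\begin{gathered}
\Psi=c_{n_1}\big(\OO(\cD)^{[n_1]}\big)\;
c\big(\RHom(\cE_2,\cE_1)\big)\;
\bar c\big(\RHom(\cE_1,\cE_2)-R\pi_*\cE_2\big),\\
W_k(\beta)=\sum_{n_1+n_2=n(\beta)}
\int_{[\Hilb^\beta]^\vir\times S^{[n_1]}\times S^{[n_2]}}\Psi .
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:main}
Under conditions (1)--(3), we have $W_k(0)=s_k(L)$ and
\begin{equation}\label{eq:main}
\nu_k(L)=\sum_{\beta\in\cB}W_k(\beta).
\end{equation}
\end{theorem}

The conditions hold for all $k$ at once as soon as $L$ is large
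(Section~\ref{sec:large}).

\begin{proposition}\label{prop:large}
Let $A$ be an ample line bundle and $B$ any line bundle on $S$. There is an
integer $d_0$ such that conditions (1)--(3) hold for $L=dA+B$ and $h=A$,
for all $d\ge d_0$ and all $1\le k\le h^0(L)/3$.
\end{proposition}

\begin{remark}
The class $\Psi$ is the one that appears in Mochizuki's formula for rank two
Donaldson invariants \cite[Chapter~7]{Mo}, which was evaluated by
G\"ottsche--Nakajima--Yoshioka \cite{GNY2}. Formally, \eqref{eq:main} is
that formula with a negative power of a tautological class inserted, in a
range where there are no semistable sheaves.
\end{remark}

\subsection{Applications}

Assume first that $p_g(S)>0$. Let $\SW(\beta)$ be the degree of
$[\Hilb^\beta]^\vir$ if $\beta^2=\beta K$, and zero otherwise. By
\cite{DKO,CK}, this is the Seiberg--Witten invariant of the class
$2\beta-K$, and it is nonzero for only finitely many $\beta$. In this case
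the sum \eqref{eq:main} can be evaluated (Section~\ref{sec:sw}).

\begin{theorem}\label{thm:sw}
If $p_g(S)>0$ and conditions (1)--(3) hold, then $\nu_k(L)$ is the
coefficient of $z^k$ in
\[
\mathsf S_L(z)\cdot\sum_{2\beta h<Mh}(-1)^{\beta K}\,\SW(\beta)
\left(\frac{w}{w-1}\right)^{\beta(L-2K)}.
\]
\end{theorem}

For $L=dA+B$ with $d$ large, every class with $\SW(\beta)\ne0$ occurs in the
sum. We obtain the following explicit values (Section~\ref{sec:explicit}).

\begin{corollary}\label{cor:explicit}
Let $L=dA+B$ with $d$ sufficiently large, and let $3k\le N$.
\begin{enumerate}
\item[(a)] If $S$ is a K3 surface, then $\nu_k(L)=2^k\binom{N-2k}{k}$.
\item[(b)] If $S$ is an abelian surface, then
$\nu_k(L)=2^k\frac{N}{N-2k}\binom{N-2k}{k}$.
\item[(c)] If $S$ is minimal of general type with $p_g>0$, and $3k=N$, then
with $a=K(L-2K)$,
\[
\nu_k(L)=2^k\,3^{\,1+\frac{K^2-\chi}{2}}
\left[\Big(\frac{1+\sqrt3}{2}\Big)^{a}
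+(-1)^{K^2+\chi}\Big(\frac{1-\sqrt3}{2}\Big)^{a}\right].
\]
\end{enumerate}
\end{corollary}

Thus for $3k=N$ a general point has $2^k$ minimal decompositions in case (a)
and $3\cdot2^k$ in case (b), whatever the Picard rank of $S$.

When $p_g=0$ we do not have a closed expression for the finite sum
\eqref{eq:main}. For toric surfaces its terms can be computed by torus
localization. The following case is the Waring problem for bihomogeneous
forms (Section~\ref{sec:quadric}).

\begin{corollary}\label{cor:quadric}
Formula \eqref{eq:main} holds, with $h=M$, for every ample line bundle on
$\PP^1\times\PP^1$ and every $k\le N/3$.
\end{corollary}

\subsection{Contents of the paper}

In Section~\ref{sec:moduli} we extend $\PP(L^{[k]})$ over a stack of rank
one sheaves which may have torsion. The base locus of the extended linear
system is a stack of pairs, and it contains the semistable pairs for all
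relevant stability parameters. In Section~\ref{sec:virtual} we show that
this base locus is open and closed in the zero locus of $3k-1$ general
sections, from which it inherits a virtual cycle of dimension zero.
Section~\ref{sec:walls} computes the wall-crossing of this cycle and proves
Theorem~\ref{thm:main}. Section~\ref{sec:applications} contains the
applications and two numerical checks.

\subsection{Conventions}

We work over $\CC$. Line bundles on $S$ are written additively in
intersection numbers and twists. Projective bundles parametrize rank one
quotients. Every projection $T\times S\to T$ is denoted by $\pi$, and
$\RHom=R\pi_*R\mathcal Hom$. We use derived stacks only to produce
obstruction theories: the classical truncation of a quasi-smooth derived
Deligne--Mumford stack has a perfect obstruction theory, which is
equivariant for any group acting on the derived stack. We write $\ft$ for
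the weight one character of $\CC^*$ and $t=c_1(\ft)$. Conditions (1)--(3)
are in force in Sections~\ref{sec:moduli}--\ref{sec:walls}.

\section{Extension of the secant bundle}\label{sec:moduli}

\subsection{Pairs}\label{sec:pairs}

A \emph{pair} $(E,s)$ consists of a torsion-free sheaf $E$ of rank two with
$\det E\cong M$ and $c_2(E)=k$, and a nonzero section $s$. Isomorphisms are
required to preserve $s$. For a family $\EE$ over $T$ we require that
$\det\EE\otimes M^{-1}$ be pulled back from $T$.

A saturated rank one subsheaf of $E$ gives an exact sequence of one of two
types,
\[
\text{(I)}\quad 0\to E_1\to E\to E_2\to0,
\qquad\qquad
\text{(II)}\quad 0\to E_2\to E\to E_1\to0,
\]
according to whether it contains $s$ or not. In both cases $s$ induces a
nonzero section of $E_1$. Hence
\begin{equation}\label{eq:pieces}
E_1=I_{Z_1}(D),\qquad E_2=I_{Z_2}(M-D)
\end{equation}
for an effective divisor $D$, possibly zero, and finite subschemes
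$Z_1\subset D$ and $Z_2\subset S$. If $\beta$ is the class of $D$, the
lengths $n_i$ of the $Z_i$ satisfy $n_1+n_2=n(\beta)$. The difference
$P_{E_2}-P_{E_1}$ of Hilbert polynomials with respect to $h$ has degree at
most one, and its linear coefficient is $(M-2\beta)h$.

A \emph{parameter} is a polynomial $\delta(m)=\delta_1m+\delta_0$ with
rational coefficients and $0<\delta_1<Mh$. Polynomials are ordered by their
values at large $m$. A pair is \emph{$\delta$-semistable} if
\[
\delta\le P_{E_2}-P_{E_1}\ \text{ for the sequence of type (I)},\qquad
\delta\ge P_{E_2}-P_{E_1}\ \text{ for all sequences of type (II)},
\]
and \emph{$\delta$-stable} if the inequalities are strict. We call a
sequence \emph{tight} if equality holds. We use the standard GIT
construction (\cite{LP}, \cite{Wandel}, \cite[Chapter~3]{Mo}): semistability
is open in flat families, and the stack of $\delta$-semistable pairs is a
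quotient $[R/G]$ of a quasi-projective scheme by a reductive group, with a
projective good quotient $R/\!\!/G$. Stable pairs have no nontrivial
automorphisms.

A parameter is \emph{critical} if it equals $P_{E_2}-P_{E_1}$ for sheaves as
in \eqref{eq:pieces} with $n_1+n_2=n(\beta)$. This forces
$\beta\in\cB\setminus\{0\}$, so there are finitely many critical parameters,
and they satisfy $1\le\delta_1\le Mh-2$. On an interval without critical
parameters, semistability is constant and agrees with stability.

\begin{lemma}\label{lem:chambers}
If $(E,s)$ is semistable for some parameter, then $s\colon\OO\to E$ does not
split. Furthermore:
\begin{enumerate}
\item[(a)] For $\delta_1=Mh-\frac12$, a pair is stable if and only if
$E/\OO$ is torsion-free and $s$ does not split.
\item[(b)] For $\delta_1=\frac12$, there are no semistable pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
A sequence of type (II) with $\beta=0$ is the same as a splitting of $s$,
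and it destabilizes because $\delta_1<Mh$. In (a), sequences of type (II)
with $\beta\neq0$ satisfy the strict inequality. The sequence of type (I)
satisfies it if and only if $\beta=0$, that is, $E_1=\OO$. In (b), degrees
are integers, so $E$ would be slope semistable. Bogomolov's inequality
\cite[Theorem~3.4.1]{HL} would then give $M^2\le4k$, contrary to (2).
\end{proof}

\subsection{The stack of sheaves}

To a pair we attach the rank one sheaf $I=(E/\OO)\otimes M^{-1}$. It has
trivial determinant and $\ch_2(I)=-k$.

\begin{lemma}\label{lem:torsion}
Suppose that $(E,s)$ is semistable for some parameter. Then every nonzero
torsion subsheaf $C\subset I$ has dimension one, and its class
$\beta=c_1(C)$ satisfies
\begin{equation}\label{eq:good}
2\beta h<Mh,\qquad \ch_2(C)\le\tfrac12\beta^2-\beta M.
\end{equation}
\end{lemma}

\begin{proof}
Consider the sequence of type (I). Semistability gives
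$(M-2D)h\ge\delta_1>0$. The torsion of $E/\OO$ is $E_1/\OO$, so
$C=(J/\OO)\otimes M^{-1}$ with $\OO\subsetneq J\subset\OO(D)$. Thus
$J=I_{Z'}(D')$ for a divisor $0<D'\le D$ and a finite subscheme $Z'$.
Therefore $c_1(C)=[D']$ and
$\ch_2(C)=\frac12D'^2-D'M-\mathrm{length}(Z')$.
\end{proof}

Consider the derived stack of rank one coherent sheaves $I$ on $S$ with
$\ch_2(I)=-k$ and a trivialization of $\det I$. Its tangent complex is the
trace-free part $R\Hom(I,I)_0[1]$ (see \cite{STV}), so it is quasi-smooth.
The torsion-free sheaves form an open substack, which is the smooth scheme
$S^{[k]}$.

\begin{lemma}\label{lem:stack}
This stack has a quasi-compact open substack $\fM$ with the following
properties.
\begin{enumerate}
\item[(a)] It contains $S^{[k]}$ and the sheaves attached to all pairs that
are semistable for some parameter.
\item[(b)] For $I\in\fM$, the torsion subsheaf of $I$ is either zero, or is
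pure of dimension one and satisfies \eqref{eq:good}.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaves in (a) form a bounded family. They have no subsheaves of
dimension zero, which on a surface is the open condition of homological
dimension at most one. Choose a quasi-compact open substack that contains
them and on which this condition holds. The Chern character of the torsion
subsheaf is a constructible function on it, so the locus where (b) fails is
constructible. We remove the closure of this locus.

It remains to see that no sheaf $I_0$ from (a) has been removed. Otherwise
$I_0$ is the special fiber of a flat family over a smooth curve whose
general fibers violate (b). By properness of the Quot scheme, their torsion
subsheaves specialize to a torsion subsheaf of $I_0$ with the same Chern
character. This is impossible if $I_0$ is torsion-free, and it contradicts
Lemma~\ref{lem:torsion} in the remaining case.
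\end{proof}

\subsection{The cofactor map}

Let $\II$ be the universal sheaf on $\fM\times S$. For $m\gg0$ the vector
bundle $V_0=\pi^*\pi_*(\II(mh))(-mh)$ surjects onto $\II$. The kernel $V_1$
is a vector bundle, since the fibers of $\II$ have homological dimension at
most one, and $\rk V_0=\rk V_1+1$. The maximal minors of $V_1\to V_0$ give a
complex
\[
V_1\longrightarrow V_0\longrightarrow\det V_0\otimes\det V_1^{-1}=\OO .
\]
This makes sense on the derived stack, because the complex is pulled back
from the smooth classical stack
$[\Hom(\CC^r,\CC^{r+1})/GL_r\times GL_{r+1}]$. We obtain a morphism
\[
\gamma\colon\II\longrightarrow\OO_{\fM\times S}.
\]
Over $S^{[k]}$ it is the inclusion of the universal ideal, by the
Hilbert--Burch theorem.

\begin{lemma}\label{lem:cofactor}
Suppose that $I\in\fM$ has nonzero torsion. Then there are a nonzero class
$\beta\in\cB$, a divisor $D\in\Hilb^\beta$, and a subscheme $Z$ of length at
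most $n(\beta)$, such that the image of
$\gamma\colon H^0(I\otimes L)\to H^0(L)$ contains $H^0(I_Z(L-2D))$.
\end{lemma}

\begin{proof}
Let $C$ be the torsion subsheaf and $\beta=c_1(C)$. The map $\gamma$ is
nonzero, so it identifies $I/C$ with an ideal $I_Z(-D)$, where $Z$ is finite
and $D$ has class $\beta$. Comparing second Chern characters and using
\eqref{eq:good}, we find
\[
\mathrm{length}(Z)=k+\tfrac12\beta^2+\ch_2(C)\le n(\beta).
\]
In particular $\beta\in\cB\setminus\{0\}$.

The image of $\gamma$ is the first Fitting ideal of $I$. At the generic
point of a curve, with uniformizer $x$, we have
$I\cong\OO\oplus\bigoplus_i\OO/x^{a_i}$, and this ideal is generated by
$x^{\sum a_i}$. Hence an equation $f$ of $D$ annihilates $C$ at the generic
points of its support. As $C$ is pure, $fC=0$. Multiplication
$f\colon I(-D)\to I$ therefore factors through $(I/C)(-D)=I_Z(-2D)$. The
composition of the resulting map $I_Z(-2D)\to I$ with $\gamma$ is the
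natural inclusion.
\end{proof}

\subsection{The moduli}\label{sec:themoduli}

On $\fM$ we define
\[
\cW=R\pi_*\big(\Cone(\gamma)\otimes L\big).
\]
For $I\in\fM$ with $I/C=I_Z(-D)$, we have
$H^2(I\otimes L)^\vee=\Hom(I,M^{-1})=H^0(D-M)=0$, because $Dh<Mh$. Together
with (1), this shows that $\cW$ is perfect of amplitude $[-1,0]$. It
restricts to $L^{[k]}$ on $S^{[k]}$, and it receives a map from
$H^0(L)\otimes\OO$.

\begin{definition}
For a subspace $U\subset H^0(L)$, put $\cW_U=\Cone(U\otimes\OO\to\cW)$, and
let $\fX_U=\PP(\cW_U)$ be its derived projectivization over $\fM$.
\end{definition}

The complex $\cW_U$ also has amplitude $[-1,0]$. If it is locally
represented by vector bundles $W_1\to W_0$, then $\fX_U$ is locally the
derived zero locus of $W_1\to\OO(1)$ on $\PP(W_0)$; see \cite{Jiang}. In
particular $\fX_U$ is quasi-smooth, and its restriction over $S^{[k]}$ is
the derived zero locus of the sections $U$ on $\PP(L^{[k]})$.

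A point of $\fX_U$ consists of $I\in\fM$ and a nonzero functional $\phi$ on
$H^0(\cW|_I)$, up to scalar, whose pullback $F\in H^0(L)^\vee$ lies in
$U^\perp$. These pullbacks form a section $F$ of $U^\perp\otimes\OO(1)$. Let
$\fP$ be its classical zero locus. It is the classical truncation of
\[
\fX_{H^0(L)}=\PP\big(R\pi_*(\II\otimes L)[1]\big),
\]
so it does not depend on $U$. By relative Serre duality, $\fP$ is the stack
of fiberwise nonsplit extensions
\begin{equation}\label{eq:extension}
0\longrightarrow\OO\stackrel{s}{\longrightarrow}\EE\longrightarrow
\II\otimes M\otimes\OO(-1)\longrightarrow0 .
\end{equation}
These extensions have no automorphisms fixing both ends, since
$\Hom(I,M^{-1})=0$. The family $(\EE,s)$ determines $\OO(1)$ through
$\det\EE=M\boxtimes\OO(-1)$, and then it determines $\II$ with the
trivialization of its determinant. By Lemmas~\ref{lem:chambers}
and~\ref{lem:stack}, the stack of $\delta$-semistable pairs is thus an open
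substack of $\fP$ for every parameter $\delta$.

\section{The virtual cycle}\label{sec:virtual}

From now on $U\subset H^0(L)$ is a general subspace of dimension $3k-1$.

\subsection{Separation of the base locus}

Condition (3) is used only in the following statement.

\begin{proposition}\label{prop:separate}
The underlying space of $\fP$ is open and closed in $\fX_U$. Its complement
consists of $\nu_k(L)$ reduced points lying over $S^{[k]}$.
\end{proposition}

\begin{proof}
We first show that $F=0$ at every point $(I,\phi)$ for which $I$ has
torsion. The functional $F$ vanishes on the image of $H^0(I\otimes L)$. By
Lemma~\ref{lem:cofactor}, it therefore lies in the constructible cone
\[
\Sigma_\beta=\bigcup_{\substack{D\in\Hilb^\beta\\
\mathrm{length}(Z)\le n(\beta)}}H^0(I_Z(L-2D))^\perp\ \subset\ H^0(L)^\vee
\]
for some nonzero $\beta\in\cB$. Since $2\beta h<Mh$, we have
$h^2(L-2D)=h^0(2D-M)=0$, and so $h^0(L-2D)\ge\chi(L-2D)$. Each subspace in
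the union thus has dimension at most
\[
n(\beta)+\chi(L)-\chi(L-2D)=n(\beta)+2\beta L-2\beta^2-\beta K .
\]
The subscheme $Z$ depends on at most $2n(\beta)$ parameters. Hence
\begin{align*}
\dim\Sigma_\beta
&\le\dim\Hilb^\beta+3n(\beta)+2\beta L-2\beta^2-\beta K\\
&=3k+\dim\Hilb^\beta-\beta(L-2K-\beta)\ \le\ 3k-1
\end{align*}
by (3). The general subspace $U^\perp$ has codimension $3k-1$, so it meets
the finitely many cones $\Sigma_\beta$ only at the origin. This proves the
claim.

The complement of $\fP$ is therefore the zero locus of $U$ on
$\PP(L^{[k]})$ away from the base locus. By Bertini's theorem it consists of
$\nu_k(L)$ reduced points.

Since $\fX_U$ is not separated, we still have to show that such a point
$(I_Z,\phi)$, with pullback $F\ne0$, does not specialize to a point of
$\fP$. Suppose it does. Then there are a discrete valuation ring $\Lambda$
and a point $(I_\Lambda,\phi_\Lambda)\in\fX_U(\Lambda)$, whose generic fiber
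is the base change of $(I_Z,\phi)$ and whose special fiber lies in $\fP$.
The composition of $\gamma$ with
$\OO_S\otimes\Lambda\to\OO_Z\otimes\Lambda$ vanishes generically, and so it
vanishes, its target being flat over $\Lambda$. This yields a map
$\Cone(\gamma)\to\OO_Z\otimes\Lambda$, compatible with the maps from
$\OO_S\otimes\Lambda$, which is an isomorphism on the generic fiber.

Pulling back $\phi$ along this map gives
$\psi\colon H^0(\cW_\Lambda)\to\Lambda$. On the generic fiber
$\phi_\Lambda=\lambda\psi$ for some $\lambda$ in the fraction field. The
pullback of $\phi_\Lambda$ to $H^0(L)$ is $\lambda F$, and it vanishes at
the closed point. Hence $\lambda$ lies in the maximal ideal. But then
$\phi_\Lambda=\lambda\psi$ is not surjective, a contradiction.
\end{proof}

Let $\fQ\subset\fX_U$ be the open derived substack with the same underlying
space as $\fP$. Its classical truncation is a nilpotent thickening of $\fP$.
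For a parameter $\delta$, let $\fQ^\delta\subset\fQ$ be the open substack
whose points are the $\delta$-semistable pairs.

\subsection{The perfect obstruction theory}

The class of the tangent complex of $\fX_U$ is
\[
R\pi_*\OO-\RHom(\II,\II)+\cW_U^\vee(1)-\OO ,
\]
which has rank $2k+(k-(3k-1))-1=0$. Serre duality gives
$\cW_U^\vee=U^\perp\otimes\OO-\RHom(\II,M^{-1})$ in $K$-theory. Substituting
\eqref{eq:extension}, we obtain
\begin{equation}\label{eq:tangent}
T^\vir_{\fQ}\big|_{\fP}
=R\pi_*\OO-\OO-\RHom(\EE,\EE)+R\pi_*\EE+U^\perp\otimes\OO(1).
\end{equation}
Without its last term, this is the usual virtual tangent class of the moduli
of pairs.

If $\delta$ is not critical, the reduction of $\fQ^\delta$ is a projective
scheme. Hence $\fQ^\delta$ is proper, and we may define
\[
e(\delta)=\deg\,[\fQ^\delta]^\vir .
\]

\begin{corollary}\label{cor:ends}
We have $e(\delta)=0$ if $\delta_1=\frac12$, and
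$e(\delta)=s_k(L)-\nu_k(L)$ if $\delta_1=Mh-\frac12$.
\end{corollary}

\begin{proof}
The first claim is Lemma~\ref{lem:chambers}(b). For the second, the part of
$\fX_U$ over $S^{[k]}$ has virtual degree
\[
\int_{\PP(L^{[k]})}c_1(\OO(1))^{3k-1}=s_k(L).
\]
By Proposition~\ref{prop:separate} and Lemma~\ref{lem:chambers}(a), it is
the disjoint union of $\fQ^\delta$ and $\nu_k(L)$ reduced points.
\end{proof}

\section{Calculation at a wall}\label{sec:walls}

Fix a critical parameter $\delta$, and let $\delta_-<\delta<\delta_+$ lie in
the two adjacent chambers. The $\delta_+$-stable pairs are the
$\delta$-semistable pairs without a tight sequence of type (I), and the
$\delta_-$-stable pairs are those without a tight sequence of type (II). In
this section we prove the following.

\begin{proposition}\label{prop:wall}
We have
\[
e(\delta_-)-e(\delta_+)=\sum
\int_{[\Hilb^\beta]^\vir\times S^{[n_1]}\times S^{[n_2]}}\Psi,
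\]
where the sum runs over all $\beta\in\cB$ and $n_1+n_2=n(\beta)$ for which
the sheaves \eqref{eq:pieces} satisfy $P_{E_2}-P_{E_1}=\delta$.
\end{proposition}

\subsection{The master space}

We use the construction of Thaddeus \cite{Th2}, in the way it is applied to
pairs in \cite{Mo}. Let $\MM^\circ\to\fQ^\delta$ be the $\CC^*$-torsor
trivializing $\OO(1)$, so that $\fQ^\delta=[\MM^\circ/\CC^*]$ and $\OO(1)$
corresponds to $\ft$. Complete $\MM^\circ$ to a $\PP^1$-bundle over
$\fQ^\delta$ by adding sections $0$ and $\infty$, the limits of
$\tau\cdot x$ as $\tau\to0$ and $\tau\to\infty$. The \emph{master space} is
the open substack
\[
\MM=\MM^\circ\ \cup\ (\fQ^{\delta_+}\times\{0\})\ \cup\
(\fQ^{\delta_-}\times\{\infty\}).
\]
It is quasi-smooth of virtual dimension one and carries a $\CC^*$-action.

\begin{lemma}\label{lem:proper}
The classical truncation of $\MM$ is a proper algebraic space.
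\end{lemma}

\begin{proof}
The claim is insensitive to nilpotent thickenings, so we may replace
$\fQ^\delta$ by the stack $[R/G]$ of semistable pairs.

In a tight sequence $\deg E_2>\deg E_1$, so $\Hom(E_2,E_1)=0$. It follows
that an automorphism of $(E,s)$ preserves the sequence. It acts trivially on
$E_1$, and it is determined by the scalar by which it acts on $E_2$, because
a map $E_1\to E_2$ that kills $s$ is zero. Thus automorphism groups act
faithfully on $\OO(1)$, and $\MM$ has trivial stabilizers.

The $\PP^1$-bundle $\PP(\OO\oplus\OO(1))$ over $R$ is projective over $R$,
and $R$ is affine over $R/\!\!/G$. Linearize the bundle so that its two
homogeneous coordinates transform as $\OO(\frac12)$ and $\OO(-\frac12)$. Its
GIT quotient is then projective over $R/\!\!/G$. By the relative
Hilbert--Mumford criterion \cite{GHH}, stability is tested on the
one-parameter subgroups for which the underlying point of $R$ has a limit in
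$R$. The nontrivial ones are the degenerations of a pair to $E_1\oplus E_2$
along a tight sequence.

On such a limit $\OO(1)$ has nonzero weight, and the sign is opposite for
the two types. Indeed, in $\MM^\circ$ the split pair is
$E_1\oplus E_2\otimes\ft^{-1}$, since $s$ is invariant and
$\det\EE=M\otimes\ft^{-1}$. So $\tau$ multiplies a class in
$\Ext^1(E_2,E_1)$ by $\tau$, and a class in $\Ext^1(E_1,E_2)$ by
$\tau^{-1}$. The criterion therefore excludes exactly the pairs with a tight
sequence of type (I) from the section $0$, and those with a tight sequence
of type (II) from the section $\infty$. No weight is zero, so all remaining
points are stable. Hence $\MM$ is the GIT quotient.
\end{proof}

\subsection{The fixed loci}

The two ends $\fQ^{\delta_+}$ and $\fQ^{\delta_-}$ are fixed, with normal
line bundles of weights $1$ and $-1$. Let $Y$ be the classical fixed locus
in $\MM^\circ$.

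\begin{lemma}\label{lem:fixed}
The scheme $Y$ is the disjoint union, over the triples $(\beta,n_1,n_2)$ in
Proposition~\ref{prop:wall}, of the incidence schemes
\[
\iota\colon\{Z_1\subset D\}\hookrightarrow
\Hilb^\beta\times S^{[n_1]}\times S^{[n_2]}.
\]
On each of them,
\begin{align*}
\iota_*[Y]^\vir&=c_{n_1}\big(\OO(\cD)^{[n_1]}\big)\cap
\big([\Hilb^\beta]^\vir\times[S^{[n_1]}]\times[S^{[n_2]}]\big),\\
N^\vir&=\big(U^\perp\otimes\OO-\RHom(\cE_2,\cE_1)\big)\,\ft
+\big(R\pi_*\cE_2-\RHom(\cE_1,\cE_2)\big)\,\ft^{-1}.
\end{align*}
\end{lemma}

\begin{proof}
On $\MM^\circ$, the section $F$ is an invariant section of
$U^\perp\otimes\ft$. It therefore vanishes on $Y$, and $Y$ maps to $\fP$
scheme-theoretically. The universal sheaf on $Y\times S$ splits into its
weight spaces. These are flat families of torsion-free rank one sheaves, of
weights $0$ and $-1$, and the first contains $s$. Such a family is an ideal
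sheaf of points tensored with its determinant. Thus
$\EE=\cE_1\oplus\cE_2\otimes\ft^{-1}$ for a unique map to the incidence
scheme. Conversely, this formula defines a family of $\delta$-semistable
fixed points over the incidence scheme.

The tangent class of $\MM^\circ$ is \eqref{eq:tangent} plus $\OO$. Its
moving part is the stated $N^\vir$. Using
$\RHom(\cE_i,\cE_i)=R\pi_*\OO-T_{S^{[n_i]}}$, its fixed part is
\[
T_{S^{[n_1]}}+T_{S^{[n_2]}}+R\pi_*\OO_\cD(\cD)-\OO(\cD)^{[n_1]}.
\]
The incidence scheme is the zero locus of the tautological section of
$\OO(\cD)^{[n_1]}$, and this description gives it a perfect obstruction
theory with the same $K$-class. On a projective scheme the virtual cycle
depends only on that class \cite[Theorem~4.6]{Siebert}. This proves the
formula for $\iota_*[Y]^\vir$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
We apply the virtual localization formula \cite{GP} to $\MM$. By
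\cite[Section~3]{CKL}, it holds for a Deligne--Mumford stack with an
equivariant perfect obstruction theory as soon as the virtual normal
complexes have global resolutions. This is the case here, since $Y$ is
projective. As $\MM$ is proper of virtual dimension one,
\[
0=\int_{[\MM]^\vir}1
=\frac{e(\delta_+)}{t}-\frac{e(\delta_-)}{t}
+\int_{[Y]^\vir}\frac1{e_{\CC^*}(N^\vir)} .
\]
Now set $t=1$. The Euler classes of $V\otimes\ft$ and $V\otimes\ft^{-1}$
become $c(V)$ and $\bar c(V)$. By Lemma~\ref{lem:fixed}, the last integral
becomes the sum in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every triple $(\beta,n_1,n_2)$ with $\beta\in\cB\setminus\{0\}$ and
$n_1+n_2=n(\beta)$ belongs to exactly one critical parameter. Summing
Proposition~\ref{prop:wall} over all critical parameters and using
Corollary~\ref{cor:ends} gives
\[
0-\big(s_k(L)-\nu_k(L)\big)=\sum_{\beta\in\cB\setminus\{0\}}W_k(\beta).
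\]
For $\beta=0$, the bundle $\OO^{[n_1]}$ has a nowhere vanishing section
unless $n_1=0$. For $n_1=0$ the last factor of $\Psi$ is $1$, and
$\RHom(\cE_2,\OO)$ differs from $-(L^{[k]})^\vee$ by a trivial bundle. Hence
$W_k(0)=s_k(L)$, and \eqref{eq:main} follows.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Large embeddings}\label{sec:large}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
We write $c$ for positive constants that depend only on $S$, $A$ and $B$.
Condition (1) holds by Serre vanishing. Condition (2) holds because
$k\le d^2A^2/6+cd$ and $M^2\ge d^2A^2-cd$.

Let $\beta\in\cB$ be nonzero and put $u=\beta A\ge1$. Since $\beta$ is
effective and $A$ is ample, $|\beta K|$ and $|\beta B|$ are at most $cu$.
The Hodge index theorem gives $\beta^2\le u^2/A^2$. For $x=u/(dA^2)$, the
two inequalities defining $\cB$ thus imply
\[
x\le\tfrac12+c/d,\qquad x-x^2\le\tfrac16+c/d .
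\]
As $x-x^2\ge\frac3{16}$ on $[\frac14,\frac34]$, we get $x<\frac14$ for large
$d$.

Fix a smooth connected curve $\Gamma$ in a multiple of $A$. For
$D\in\Hilb^\beta$, the restriction sequences for the bundles $D-j\Gamma$
show that
\[
h^0(D)\le\sum_{j\ge0}\max(0,\,D\Gamma-j\Gamma^2+1)\le\frac{u^2}{2A^2}+cu .
\]
The fibers of $\Hilb^\beta\to\Pic(S)$ are linear systems, so
$\dim\Hilb^\beta$ obeys a bound of the same form. Therefore
\[
\beta(L-2K-\beta)-\dim\Hilb^\beta\ \ge\ du-\frac{3u^2}{2A^2}-cu\ \ge\
u\Big(\frac{5d}8-c\Big),
\]
which is positive for large $d$. This is (3).
\end{proof}

\subsection{Surfaces with a holomorphic two-form}\label{sec:sw}

We use two known results.

First, a surface with $p_g>0$ has simple type
\cite[Proposition~4.20]{DKO}. Explicitly, let $\theta$ be the first Chern
class of the restriction of $\OO(\cD)$ to $\Hilb^\beta\times\{\mathrm{pt}\}$.
If $\beta^2\ne\beta K$, then all classes $\theta^i\cap[\Hilb^\beta]^\vir$
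push forward to zero in the homology of $\Pic(S)$.

Second, replace $\OO(\cD)$ in \eqref{eq:W} by a fixed line bundle of class
$\beta$, and form
\[
\mathsf Z(z)=\sum_{n_1,n_2\ge0}z^{n_1+n_2}
\int_{S^{[n_1]}\times S^{[n_2]}}\Psi .
\]
Its constant term is $\epsilon=(-1)^{\chi(M-\beta)-\chi(M-2\beta)}$. The
coefficients of $\epsilon\mathsf Z$ are universal polynomials in the numbers
\[
L^2,\quad LK,\quad K^2,\quad\chi,\quad\beta^2,\quad\beta K,\quad\beta L,
\]
and $\epsilon\mathsf Z$ is multiplicative under disjoint unions of surfaces.
Consequently $\epsilon\mathsf Z$ is a product of seven universal series in
$1+z\QQ[[z]]$, raised to these seven powers. This is the theorem of
Ellingsrud--G\"ottsche--Lehn \cite{EGL}, in the form for products of Hilbert
schemes given in \cite[Section~5]{GNY1}; see also \cite[Section~3]{GK}.

\begin{proof}[Proof of Theorem~\ref{thm:sw}]
The bundle $\OO(\cD)$ is the pullback of a Poincar\'e bundle, twisted by a
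line bundle of class $\theta$. So the integral of $\Psi$ over the two
Hilbert schemes of points is a polynomial in $\theta$ with coefficients
pulled back from $\Pic(S)$. Hence $W_k(\beta)=0$ unless $\beta^2=\beta K$.

Suppose that $\beta^2=\beta K$, and put $j=\beta(L-2K)$. Then
$[\Hilb^\beta]^\vir$ is a zero-cycle of degree $\SW(\beta)$, while
$n(\beta)=k-j$ and $\epsilon=(-1)^{\beta M}=(-1)^{j+\beta K}$. For $\beta=0$
we have $\mathsf Z=\mathsf S_L$. It follows that there are universal series
$P\in\QQ[[z]]^\times$ and $Q\in z\,\QQ[[z]]^\times$ such that
\begin{equation}\label{eq:PQ}
W_k(\beta)=\SW(\beta)\cdot[z^k]\big(\mathsf S_L\,P^{\beta K}Q^{j}\big).
\end{equation}
The right side vanishes if $n(\beta)<0$. It remains to show that $P=-1$ and
$Q=w/(w-1)$. We deduce this from the birational invariance of $\nu_k$.

Let $S_0$ be a K3 surface with $\Pic(S_0)=\ZZ A$ and $A$ ample. Let $S$ be
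its blow-up at a point, so that $K$ is the class of the exceptional curve.
Take $L=dA+mK$ with $m\in\{0,1\}$. Take $h=lA-K$, where $l$ is so large that
$lA-4K$ is ample. Fix $k$ and let $d$ be large compared to $k$. Conditions
(1) and (2) hold, since $H^i(S,L)=H^i(S_0,dA)$.

Let $\beta=pA+qK\in\cB$. From $\beta(lA-4K)\ge0$ we get
$\beta h\ge\frac34lpA^2$. As $Mh\le ldA^2$, this gives $0\le p<2d/3$.
Moreover
\[
k\ge\beta(M-\beta)=p(d-p)A^2+q(q+1-m)\ge p(d-p)A^2,
\]
so $p=0$ and $q\ge0$. The scheme $\Hilb^{qK}$ is a point, and
$\beta(L-2K-\beta)=q(q+2-m)$ is positive for $q>0$. This verifies (3). The
virtual dimension of $\Hilb^{qK}$ is $-q(q-1)/2$, so only $q=0$ and $q=1$
contribute, each with $\SW=1$.

The same estimate on $S_0$ gives $\cB=\{0\}$, so
$\nu_k(S_0,dA)=s_k(dA)$. The linear systems $|L|$ and $|dA|$ agree away from
the exceptional curve, so $\nu_k(S,L)=\nu_k(S_0,dA)$. Theorem~\ref{thm:main}
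and \eqref{eq:PQ} now give
\[
\mathsf S_L\cdot\big(1+P^{-1}Q^{2-m}\big)=\mathsf S_{dA}
\]
up to any prescribed order in $z$, once $d$ is large. By \eqref{eq:lehn},
the ratio $\mathsf S_{dA}/\mathsf S_L=(1-2w)^{1-m}/(1-w)^{2-m}$ is
independent of $d$. For $m=1$ and $m=0$ we obtain
\[
P^{-1}Q=\frac{w}{1-w},\qquad P^{-1}Q^2=-\frac{w^2}{(1-w)^2}.
\]
Hence $Q=w/(w-1)$ and $P=-1$.
\end{proof}

\subsection{Explicit values}\label{sec:explicit}

Put $u=w(1-w)$. Then $(1-2w)^2=1-4u$ and $1-6w+6w^2=1-6u$. Differentiating
\eqref{eq:lehn} gives $dz/z=du/\big(u(1-4u)(1-6u)\big)$. So for any Laurent
series $\Theta(w)$,
\begin{equation}\label{eq:residue}
[z^k]\,\mathsf S_L\Theta
=[u^k]\ \Theta\,(1-w)^a(1-2w)^{b-4k-2}(1-6u)^{3k-N-1}.
\end{equation}
By Riemann--Roch, $b=2N+\chi-K^2-a$.

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
By \cite{DKO,CK}, on a K3 or abelian surface the only nonzero invariant is
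$\SW(0)=1$. On a minimal surface of general type with $p_g>0$, the nonzero
invariants are $\SW(0)=1$ and $\SW(K)=(-1)^\chi$.

In cases (a) and (b) we have $\Theta=1$ and $a=0$. The substitution
$v=u/(1-6u)$ turns \eqref{eq:residue} into
\[
[v^k](1+2v)^{N-2k}\qquad\text{and}\qquad[v^k](1+2v)^{N-2k-1}(1+6v),
\]
respectively. These are the stated numbers.

In case (c), we get $\nu_k(L)=[u^k]\,G/(1-6u)$ with
\[
G=\big((1-w)^a+(-1)^{K^2+\chi}(-w)^a\big)(1-2w)^{2k-2+\chi-K^2-a}.
\]
Here $a\ge0$ for large $d$, and the last exponent equals
$M^2-4k+3\chi-2\ge0$. So $G$ is a polynomial in $w$. It is invariant under
$w\mapsto1-w$, hence it is a polynomial in $u$. Noether's inequality
$K^2\ge2\chi-6$ and $K^2\ge1$ give $\chi-K^2\le3$. Thus $G$ has degree at
most $2k+1$ in $w$, and so at most $k$ in $u$. Therefore
$\nu_k(L)=6^kG|_{u=1/6}$. We evaluate at $w=(3-\sqrt3)/6$, where
\[
1-2w=\frac1{\sqrt3},\qquad
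1-w=\frac1{\sqrt3}\cdot\frac{1+\sqrt3}{2},\qquad
-w=\frac1{\sqrt3}\cdot\frac{1-\sqrt3}{2},
\]
and obtain the formula.
\end{proof}

\subsection{Bihomogeneous forms}\label{sec:quadric}

\begin{proof}[Proof of Corollary~\ref{cor:quadric}]
Condition (1) is clear. Write $M=(p,q)$, so that $N=(p-1)(q-1)$. Then
$4k<2pq=M^2$, which is (2). Write a nonzero class in $\cB$ as
$\beta=(xp,yq)$ with $x,y\ge0$. The inequality $2\beta M<M^2$ says that
$x+y<1$, so $4xy\le x+y$. Since $\dim\Hilb^\beta=xypq+xp+yq$, we find
\[
\beta(L-2K-\beta)-\dim\Hilb^\beta=pq(x+y-3xy)+xp+yq>0 .
\]
This is (3).
\end{proof}

\subsection{Relation to two classical cases}

We compare \eqref{eq:main} with known values in two cases where the Segre
number is negative. Suppose that $S$ is rational, that $n(\beta)=0$, and
that $\Hilb^\beta=\PP^v$ has the expected dimension. Then \eqref{eq:W} reads
\[
W_k(\beta)=(-1)^{\chi(M-\beta)-\chi(M-2\beta)}\,
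[x^v]\ \frac{(1+2x)^{(M-2\beta)^2+2}}{(1+x)^{\chi(M-\beta)}}.
\]

Let $S=\PP^1\times\PP^1$, $L=\OO(3,3)$ and $k=5$. The nonzero classes in
$\cB$ are the two rulings, and
\[
s_5(L)=[w^5]\frac{(1-2w)^{32}}{(1-w)^{34}(1-6w+6w^2)^2}=-62,
\qquad
W_5(\beta)=[x]\frac{(1+2x)^{32}}{(1+x)^{30}}=34 .
\]
So $\nu_5(L)=-62+2\cdot34=6$. This is the degree of the determinant of the
$6\times6$ catalecticant matrix, which vanishes on the hypersurface
$\sigma_5\subset\PP^{15}$.

Let $S=\PP^2$, $L=\OO(5)$ and $k=7$. The only nonzero class in $\cB$ is that
of a line, and conditions (1)--(3) hold. We have
\[
s_7(L)=[w^7]\frac{(1-2w)^{38}}{(1-w)^{41}(1-6w+6w^2)}=-741,
\qquad
W_7(\beta)=[x^2]\frac{(1+2x)^{38}}{(1+x)^{36}}=742 .
\]
So $\nu_7(L)=1$, in agreement with Hilbert's theorem on ternary quintics
\cite[0.4]{RS}.

\end{document}
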